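\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\title{Patching resolutions of fourfolds in positive characteristic}
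\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over an algebraically closed field of positive characteristic, we prove that a fourfold which has log resolutions locally for the Zariski topology has a global one. The global resolution can be chosen to be an isomorphism over the smooth locus, even if the local ones are not. This extends Zariski's patching theorem to dimension four: local uniformization and local principalization imply resolution. It also gives resolutions preserving the smooth locus for all fourfolds that locally carry a non-trivial torus action. The proof combines a logarithmic weak factorization theorem for threefolds, obtained from Cox rings, with a surgery by standard flips.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a normal variety and $\Delta$ a reduced Weil divisor on it. A \emph{log resolution} of $(X,\Delta)$ is a proper birational morphism $Y\to X$ from a smooth variety such that the strict transform of $\Delta$ and the exceptional prime divisors form a simple normal crossing (snc) divisor. We call this divisor the \emph{boundary} of $Y$. The log resolution is \emph{strong} if it is an isomorphism over the locus where $X$ is smooth and $\Delta$ is snc.

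Zariski \cite{Zar44} divided the resolution problem into a local part, the uniformization of valuations, and a global part, the patching of the local solutions. He solved the second in dimension three, using principalization of ideals on smooth threefolds and the factorization of birational maps of smooth surfaces. His argument underlies the resolution of threefolds in positive characteristic by Abhyankar \cite{Abh66} (see also \cite{Cut09}) and by Cossart and Piltant \cite{CP08,CP19}. Piltant \cite{Pil13} gave it an axiomatic form, with local uniformization and principalization among the axioms. To our knowledge, it has remained open whether such a patching theorem holds in dimension four. In characteristic zero, Hironaka's proof \cite{Hir64} bypasses the question. Temkin's localization argument \cite[Proposition 2.3.4]{Tem08} works in every dimension, but its hypothesis concerns all blow-ups of the local schemes and prescribes where the local resolutions may be centred.

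Several general existence theorems have recently been announced. The report \cite{JS26} sketches a proof of resolution when the characteristic is large relative to the dimension. It also mentions an anonymous Lean project containing a proof in every characteristic; we do not know which form of resolution that project asserts. See also the announcements \cite{Hu26,Tia26}. We have not verified these works, and nothing below depends on them.

\subsection*{Main results.}
We fix an algebraically closed field $k$ of characteristic $p>0$. No restriction is placed on $p$.

\begin{theorem}\label{main}
Let $X$ be a normal variety of dimension four and $\Delta$ a reduced Weil divisor on $X$. If every point of $X$ has a Zariski neighbourhood over which $(X,\Delta)$ has a log resolution, then $(X,\Delta)$ has a strong log resolution.
\end{theorem}

The local resolutions need not be compatible with each other, and they may modify the smooth locus arbitrarily. In particular, a fourfold with one log resolution has a strong one. The first consequence is Zariski's patching theorem in dimension four.

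\begin{corollary}\label{patching}
Let $\mathcal K/k$ be a function field of transcendence degree four. Assume the following.
\begin{itemize}
\item[(LU)] Every valuation ring of $\mathcal K/k$ has a centre on some smooth model of $\mathcal K$.
\item[(LP)] For every non-zero ideal sheaf $I$ on a smooth model of $\mathcal K$, every point has a neighbourhood with a proper birational modification which is smooth, on which $I$ is invertible, and on which the zero locus of $I$ and the exceptional divisors form an snc divisor.
\end{itemize}
Then every normal model of $\mathcal K$, with any reduced divisor, has a strong log resolution.
\end{corollary}

The second consequence is unconditional. Its local input is the resolution of varieties with a torus action constructed by Mart\'inez-N\'u\~nez \cite{MN26}, which in general modifies the smooth locus.

\begin{corollary}\label{graded}
Let $X$ be a variety of dimension four. Assume that every point has a neighbourhood which is \'etale over a fourfold with a non-trivial $\Gm$-action. Then there is a proper birational morphism $Y\to X$, with $Y$ smooth, which is an isomorphism over the smooth locus of $X$.
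\end{corollary}

Theorem \ref{main} does not assert that local log resolutions always exist. The morphisms it produces are proper, and we do not claim that they are projective.

\subsection*{Sketch of the proof.}
Let $O\subset X$ be open. We show that if one log resolution over $O$ extends to $X$, then all of them do. There are two steps.

The first is to connect two log resolutions by blow-ups and blow-downs over the points of codimension at most three. This requires weak factorization for threefolds with boundary, over imperfect residue fields. Weak factorization is known in characteristic zero \cite{Wlo03,AKMW02}. We know no reference in characteristic $p$ (compare \cite[Section 2.3]{BK23}), so we prove the case we need. We run a minimal model program and view each step as a variation of quotients of a Cox ring by a torus, as in \cite{Tha96,HK00}. These Cox rings turn out to be hypersurfaces $xy=f$, with $f$ in three variables, and can be resolved by resolving $f$.

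The second step is to show that extendability is invariant under a blow-up. The difficult direction is the blow-down, since the closure of the exceptional divisor need not be a projective bundle. We turn it into one by standard flips over $X\smallsetminus O$, guided by a second use of weak factorization.

\subsection*{Notation and conventions.}
Varieties are integral, separated and of finite type over $k$. An \emph{snc pair} is a regular excellent scheme with a reduced snc divisor. A \emph{threefold} is an integral separated scheme, of finite type over a localization of a finitely generated $k$-algebra, whose closed points have codimension three. Canonical divisors are defined by differential forms of top degree over $k$. For singularities of pairs and the different we follow \cite{Kol13}.

\subsection*{Layout of the paper.}
Section \ref{prelim} collects facts on blow-ups and toric charts. Section \ref{sec:wf} proves weak factorization for threefolds. Section \ref{sec:ext} contains the surgery and the proof of Theorem \ref{main}. The two corollaries are deduced in Section \ref{sec:app}.

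\section{Preliminaries on blow-ups and toric charts}\label{prelim}

\subsection{Admissible blow-ups.}
Let $(M,D)$ be an snc pair. A closed subscheme $C$ is \emph{admissible} if at each of its points there is a regular system of parameters such that $C$ is defined by some of them and each component of $D$ through the point by one of them. The blow-up along $C$, with boundary the strict transform of $D$ plus the exceptional divisor, is an \emph{admissible blow-up}. We need the following form of embedded resolution of surfaces, which preserves the normal crossing locus in the spirit of \cite{Sza94}.

\begin{proposition}\label{ER}
Let $(M,D)$ be an snc pair and $S\subset M$ a reduced closed subscheme of pure dimension at most two. Let $V\subset M$ be the largest open subset on which $S$ is admissible. Then the strict transform of $S$ becomes admissible after admissible blow-ups centred over $S\smallsetminus V$. If a divisible group acts on $(M,D,S)$, the centres can be chosen stable.
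\end{proposition}

\begin{proof}
The canonical sequence of \cite[Theorem 0.3 and Section 5]{CJS} consists of admissible blow-ups, commutes with automorphisms, and eliminates the maximal Hilbert--Samuel strata one after another. We stop it on each connected component of the strict transform as soon as that component is regular. This uses only centres over the singular locus of $S$. So we may assume that $S$ is regular and irreducible. If $S$ is a curve, point blow-ups finish the proof.

Let $S$ be a surface. Call the present components of $D$ not containing $S$ \emph{old}, and call later exceptional divisors \emph{new}. Let $G_j$ be the divisors cut on $S$ by the old components. After blowing up points of $S\smallsetminus V$, we may assume that at every point of $S\smallsetminus V$:
\begin{itemize}
\item the traces of the old and new components have snc support, and at most one curve of this support meets $V$;
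\item any two of the $G_j$ are comparable as effective divisors.
\end{itemize}
For the second condition, note that $G_i-G_j$ is simply pulled back when both components pass through the centre. The trace of a new component is a single reduced curve or empty, and distinct new components have no curve of $S$ in common.

Among the curves in $S\smallsetminus V$, choose $\gamma$ lying on the largest number of old components, and suppose this number is positive. By comparability, every old component meeting $\gamma$ contains it. Through a point of $\gamma$ passes at most one new component not containing $\gamma$, and it is transversal to $\gamma$. So $\gamma$ is admissible. Blowing it up does not change $S$, subtracts $\gamma$ from every trace containing it, and creates a new component with trace $\gamma$. The conditions above persist. After finitely many steps no $G_j$ contains a curve of $S\smallsetminus V$, and then $S$ is admissible.

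All choices were made in canonical finite sets, on which a divisible group acts trivially.
\end{proof}

\begin{lemma}\label{common}
Let $(Y_1,D_1)$ and $(Y_2,D_2)$ be snc threefolds, proper over a common base, which agree on a dense open subset $V$ with $Y_i\smallsetminus V\subset D_i$. Then there is a regular threefold, projective and birational over both and isomorphic to them over $V$, on which the preimage of $D_i$ is snc.
\end{lemma}

\begin{proof}
By \cite[5.7.12]{RG71}, there is a blow-up of $Y_1$ centred outside $V$ which is projective over $Y_2$. We dominate it by a regular blow-up, using principalization on regular threefolds \cite[Section 4]{CP19}, and we also make the complement of $V$ a divisor. Then we apply Proposition \ref{ER} to the components of the boundary, one at a time.
\end{proof}

\subsection{Locally toric morphisms.}
Fix an snc threefold $(Y,D)$ and an open subset $V\supset Y\smallsetminus D$. The boundary of a scheme over $Y$ is the preimage of $D$. A \emph{model} is a normal threefold, proper and birational over $Y$, and isomorphic to $Y$ over $V$. For snc models we write $Y_1\sim Y_2$ if they are connected, through models, by admissible blow-ups and blow-downs centred outside $V$.

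A \emph{chart} at a closed point $q$ of a model $Q$ is a regular morphism from $\Spec\cO_{Q,q}$ to an affine toric threefold $X_\sigma$, sending $q$ to the fixed point, such that the boundary is the preimage of a toric divisor. The model is \emph{locally toric} if it has a chart at every closed point. A morphism of models $Q'\to Q$ is \emph{locally toric} if every closed point of $Q$ has a chart in which $Q'$ is pulled back from a subdivision of $\sigma$.

W{\l}odarczyk \cite[Theorem 1.0.1]{Wlo22} constructs, in every characteristic, a projective resolution of \'etale locally toric varieties which commutes with smooth morphisms and preserves the smooth locus. After spreading out, it applies to a locally toric model $Q$ and gives a model $Q^{\can}$. By functoriality, in any chart $Q^{\can}$ is pulled back from a regular subdivision of $\sigma$. In particular, it is an snc model.

\begin{lemma}\label{toric}
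If $Q'\to Q$ is locally toric, then $Q'^{\can}\sim Q^{\can}$.
\end{lemma}

\begin{proof}
The two resolutions differ over finitely many points of codimension two of $Q$. Over such a point, we reach a common model by repeatedly blowing up points at which the map from one resolution to the other is undefined. In every chart, the closure of such a point is a component of the preimage of an orbit closure. It is therefore admissible, and we blow it up globally.

The two models now differ only over finitely many closed points. In a chart at such a point, they come from two regular subdivisions which agree on the boundary of $\sigma$. These are connected by regular star subdivisions and their inverses, leaving the common cones unchanged \cite{Mor96,Wlo97,AMR99}. The corresponding centres lie over the closed point, so they define global admissible blow-ups.
\end{proof}

\subsection{Torus quotients.}
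Let $T$ be a torus with character lattice $\Lambda$. Let $R$ be a $\Lambda$-graded $k$-algebra, finitely generated over an excellent local ring $R_0$ with residue field $\kappa$. It has a unique maximal homogeneous ideal $\m$, and $R/\m=\kappa[\tau^{\pm1}]$ for a tuple $\tau$ of homogeneous units. The \emph{graded completion} $R^\wedge:=R\otimes_{R_0}\widehat R_0$ is the degreewise $\m$-adic completion. For homogeneous variables $w$, we write $\kappa[\tau^{\pm1}]\langle w\rangle$ for the degreewise $(w)$-adic completion of the polynomial ring. If $R$ is regular and $w$ is a minimal system of homogeneous generators of $\m$, then $R^\wedge\cong\kappa[\tau^{\pm1}]\langle w\rangle$.

\begin{lemma}\label{git}
Let $Z$ be a model, and let $B$ be a $T$-scheme, affine and of finite type over $Z$, with quotient $Z$. Let $\tilde B\to B$ be projective and equivariant, with a linearized relatively ample line bundle $L$. Assume that $\tilde B$ is integral, snc, and a $T$-torsor over $V$. For $\chi\in\Lambda_\QQ$, let $Q_\chi$ be its GIT quotient for $L$ twisted by $\chi$. Then each $Q_\chi$ is a locally toric model, and $Q_\chi^{\can}\sim Q_{\chi'}^{\can}$ for all $\chi,\chi'$.
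\end{lemma}

\begin{proof}
Over the local ring of a closed point of $Q_\chi$, the semistable locus is $\Spec R$ with $R$ regular and as above. Choose $w$ containing the equations of the boundary components. Comparing graded completions shows that $k[\tau^{\pm1},w]_0\to R_0$ is a chart and that $R$ is the base change of $k[\tau^{\pm1},w]$.

For $\chi'$ close to $\chi$, the morphism $Q_{\chi'}\to Q_\chi$ is locally the $\operatorname{Proj}$ of the sum of the graded pieces of $R$ along a ray. These pieces are generated by monomials, so the morphism is locally toric. The segment between two characters meets finitely many GIT classes, and we conclude by Lemma \ref{toric}.
\end{proof}

\section{Weak factorization for threefolds via Cox rings}\label{sec:wf}

In this section we prove the following statement.

\begin{theorem}\label{wf}
Let $(Y_1,D_1)$, $(Y_2,D_2)$ and $V$ be as in Lemma \ref{common}. Then the two pairs are connected by admissible blow-ups and blow-downs centred outside $V$. Every intermediate threefold is proper over $Y_1$ or over $Y_2$.
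\end{theorem}

By Lemma \ref{common}, it suffices to fix $(Y,D)$ and $V$ as in Section \ref{prelim}, and to prove $Y_0\sim Y$ for an snc model $Y_0$ which is projective over $Y$.

\subsection{The minimal model program and its Cox rings.}
Since $Y$ is regular, $Y_0$ has a relatively ample exceptional divisor. We perturb its coefficients to be linearly independent over $\QQ$. By \cite[Theorems 2 and 9]{Kol21}, which extend \cite{HW22}, the $(K_{Y_0}+D_0)$-minimal model program over $Y$ with scaling of this divisor exists and terminates in every characteristic:
\[
Y_0\dashrightarrow Y_1\dashrightarrow\dots\dashrightarrow Y_m.
\]
From now on $Y_i$ denotes these models and $D_i$ their boundaries. The pairs $(Y_i,D_i)$ are dlt. The exceptional prime divisors are $\QQ$-Cartier, so $Y_i$ is $\QQ$-factorial.

The $i$-th step is a divisorial contraction $\phi:Y_i\to Z=Y_{i+1}$ or the flip of a small contraction $\phi:Y_i\to Z$. The class of the semiample $\mathbb R$-divisor defining $\phi$ lies in only one rational hyperplane of $N^1(Y_i/Y)$, by the choice of coefficients. Hence the contracted curves span a single ray, and divisors of degree zero on a contracted curve $\ell$ have multiples pulled back from $Z$.

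Some component $S_-$ of $D_i$ is negative on $\ell$, because an effective exceptional divisor is anti-ample over $Y$. The pull-back of $D$ has support $D_i$ and degree zero on $\ell$, so another component $S_+$ is positive on $\ell$. The use of two such components goes back to \cite{HW22}.

Fix a rational top form $\eta$ on $Y_0$, with divisor $K$. Let $\Lambda$ be the free abelian group on $K$ and the components of $D_0$, and let $T:=\Spec k[\Lambda]$. Elements of $\Lambda$ define divisors on each $Y_i$ by push-forward. Put
\[
\mathcal R_i:=\bigoplus_{\lambda\in\Lambda}\cO_{Y_i}(\lambda)\chi^\lambda,\qquad
P_i:=\Spec_{Y_i}\mathcal R_i,\qquad B:=\Spec_Z\phi_*\mathcal R_i.
\]
The scheme $P_i$ is normal, $P_i\to Y_i$ is a geometric quotient, and it is a torsor over the regular locus. The algebra $\phi_*\mathcal R_i$ is finitely generated, because the $i$-th step exists. The normal scheme $B$ contains $P_i$ (resp.\ $P_{i+1}$) as the open set where some homogeneous function of positive (resp.\ negative) degree on $\ell$ does not vanish. The complement of $P_i$ has codimension at least two, since $P_i$ and $B$ have the same functions.

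Each boundary component has a homogeneous equation $s_j$, the character of the corresponding basis element of $\Lambda$. Let $\dlog\chi$ be the invariant top form of $T$. The form
\[
\Omega:=\chi^{-K}\,\eta\wedge\dlog\chi
\]
generates the canonical sheaf over the regular locus of $Y_i$, hence on all of $B$.

\begin{lemma}\label{last}
The morphism $Y_m\to Y$ is locally toric, and $P_m$ is snc.
\end{lemma}

\begin{proof}
By the negativity lemma, the exceptional divisors of $Y_m$ are log canonical places of $(Y,D)$. They are therefore monomial valuations in the boundary equations. As $Y_m$ has an ample exceptional divisor, it is the $\operatorname{Proj}$ of an algebra of monomial ideals. Its fans are simplicial, and $P_m$ is locally the product of the toric Cox construction with a torus.
\end{proof}

\subsection{The local equation of the Cox ring.}
We say that $P_i$ is \emph{of type A} if it is snc outside finitely many closed orbits, and its graded completion at each of these has the form
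\[
\kappa[\tau^{\pm1}]\langle x,y,u,t\rangle/(xy-f),
\]
where $f\in\kappa[\tau^{\pm1}]\langle u,t\rangle$ is homogeneous and not divisible by $t$, and the boundary is $t=0$.

Let $z\in Z$ be a closed point over which $\phi$ is not an isomorphism. Let $R$ be the stalk of $\phi_*\mathcal R_i$ at $z$. The degrees of its homogeneous units form a subgroup of finite index in $\ell^\perp$, so $\m$ has height four. Let $s$ and $t$ be the equations of $S_-$ and $S_+$.

\begin{proposition}\label{equation}
Every $P_i$ is of type A. Moreover, either $\Spec R$ is snc, or its boundary is $st=0$ and
\[
R^\wedge\cong\kappa[\tau^{\pm1}]\langle x,y,u,s,t\rangle/(xy-f(u,s,t)),
\]
with $f$ homogeneous and $f(u,0,0)=u^n$ for some $n\geq2$.
\end{proposition}

\begin{proof}
We use descending induction on $i$, starting from Lemma \ref{last}. Thus $P_{i+1}$ is of type A. We work over $\cO_{Z,z}$.

\emph{Step 1: choice of a stratum.}
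If $(Y_i,D_i)$ has a zero-dimensional log canonical centre over $z$, let $C$ be such a point. Otherwise, let $C$ be a component of $S_-\cap S_+$, which is non-empty because $\ell\subset S_-$ meets $S_+$. In the latter case, adjunction shows that the normalizations of $S_\pm$ are plt with their differents. Hence the curves of coefficient one on them are regular and disjoint \cite[Theorem 2.31]{Kol13}, and the different $\sum d_c\,c$ on the normalization $C^\nu$ has all $d_c<1$.

Let $s_1,\dots,s_r$ be the equations of the components containing $C$, so that $r\in\{2,3\}$. The generic point of $C$ is an snc point. It determines a minimal prime $\p$ of $I:=(s_1,\dots,s_r)$. Let $\bar R$ be the normalization of $R/\p$; its function field is $k(C)(\Lambda)$. Let $\theta$ be the residue of $\Omega':=\Omega/s_1\cdots s_r$ along $\p$, and put $\theta':=\theta/\prod_{j>r}s_j$.

\emph{Step 2: the form $\theta'$ has no poles on $\Spec\bar R$.}
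It is homogeneous of degree $-(K+D_0)$, so it suffices to consider an invariant prime divisor $\Gamma$. The valuation $\ord_\Gamma$ restricts to $e\cdot\ord_c$ on $k(C)$, for some $c\in C^\nu$ and $e\geq0$. When $C$ is a point, $e=0$.

For large and divisible $a$, choose $g\in R$ of degree $-a(K+D_0)$ which, as a section on $Y_i$, does not vanish at the image of $c$. Then $\theta'^a/g$ is the product of $(\dlog\chi)^a$ with a pluricanonical form on $C$ of order $-ad_c$ at $c$. Since $\Gamma$ is a monomial valuation on $(C^\nu,c)\times T$, we get
\begin{equation}\label{order}
a\,(\ord_\Gamma\theta'+1)=\ord_\Gamma g+a\,e\,(1-d_c).
\end{equation}
If $\Gamma$ meets the preimage of $P_i$, then $e>0$. Otherwise $\ord_\Gamma g>0$. In both cases the right-hand side is positive, so $\ord_\Gamma\theta'\geq0$.

\emph{Step 3: the form $\theta$ has no zeros.}
The Cartier operator $\operatorname{Tr}$ defines a $p^{-1}$-linear map $\psi:R\to R$ by $\operatorname{Tr}(g\Omega')=\psi(g)\Omega'$. It preserves each $(s_j)$, hence $I$ and its minimal primes. Residues commute with the Cartier operator, so on the fraction field of $R/\p$ we have $\operatorname{Tr}(g\theta)=\psi(g)\theta$.

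The identity $g\psi(g')=\psi(g^pg')$ shows that $\psi$ preserves the conductor of $R/\p\subset\bar R$, and then that it preserves $\bar R$. The last property means that $\theta$ has no zeros. Together with Step 2, this shows that $\theta$ generates the canonical module of $\bar R$ and that the $s_j$ with $j>r$ are units. In particular, $\psi$ generates $\operatorname{Hom}(F_*\bar R,\bar R)$.

\emph{Step 4: the ring $\bar R$ has toric singularities.}
If $r=3$, its homogeneous primes have height at most one, so it is regular. If $r=2$ and $C$ is not contracted, then $\bar R_0$ is a semilocal Dedekind domain. Over each of its local rings, the normal graded ring $\bar R$ is defined by finitely many monomial inequalities in a uniformizer and the characters.

Suppose that $r=2$ and $C$ is contracted. On the normalization of $S_-$, the curve $C$ is disjoint from the rest of the trace of $S_+$, and $S_+\cdot C>0$. So $C^2>0$ there, $S_-$ is contracted to $z$, and $Z=Y_{i+1}$.

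Let $S'\subset Z$ be the image of $S_+$. Since $P_{i+1}$ is of type A, its divisor $t=0$ is, after graded completion over $z$, either regular or given by $xy=u^n$ in homogeneous coordinates. Thus the completion of $S'$ at $z$ is a toric surface. Away from its toric boundary the torus acts freely and $P_{i+1}$ is snc with a single boundary component. So the different of $S'$ is supported on the toric boundary.

The fibre of $S_+^\nu\to S'$ over $z$ is connected and consists of disjoint curves, so it equals $C^\nu$. Take the minimal resolution of the completion of $S'$, and blow up the successive centres of $C$ until $C$ appears. It is then a projective line over a finite extension of $\kappa$. It meets the rest of the total transform of the toric boundary in at most two rational points, which we call $0$ and $\infty$. By Zariski's main theorem, this surface maps to $S_+^\nu$, isomorphically near the other points of $C$. Hence $C^\nu\cong\PP^1$ and $d_c=0$ for $c\neq0,\infty$.

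In this case, only closed orbits of codimension two in $\Spec\bar R$ lie outside the preimage of $P_i$. So the invariant prime divisors are the orbits $\Gamma_c$ over the points $c\in C^\nu$. For $c\neq0,\infty$, formula \eqref{order} and Step 3 give $e=1$. Since $\operatorname{Pic}(\Gm)=0$, we can multiply the characters by rational functions on $C$ so that they have order zero along all these $\Gamma_c$. Then $\bar R$ is the subring of a Laurent polynomial ring defined by the two monomial valuations $\Gamma_0$ and $\Gamma_\infty$.

\emph{Step 5: we have $R/I=\bar R$.}
We use the usual argument of $F$-adjunction (compare \cite{Sch09}). By Step 4, $\bar R$ is strongly $F$-regular. By Step 3, its only non-zero $\psi$-stable ideal is therefore the unit ideal. Applied to the conductor, this gives $R/\p=\bar R$. Applied to $\psi(\bar R)$, it shows that the homogeneous ideal $\psi(R)$ is not contained in $\m$. So $\psi$ is surjective, and every $\psi$-stable ideal of $R$ is radical. A second minimal prime of $I$ would map to a non-zero proper $\psi$-stable ideal of $\bar R$. Hence $I=\p$.

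\emph{Step 6: the equation.}
If $\bar R$ is regular, then $\Spec R$ is snc. Otherwise $r=2$, and $R/(s,t)$ is toric and Gorenstein with a two-dimensional cone. Its graded completion is thus given by $xy=u^n$ with $n\geq2$. Lifting the generators, we see that $R^\wedge$ is defined by one homogeneous equation congruent to $xy-u^n$ modulo $(s,t)$. By Hensel's lemma we can translate $x,y$ to remove the terms linear in them, and then factor the part lying in $(x,y)^2$. This gives the asserted form.

The locus where $\Spec R$ is not snc lies in $x=y=f=st=0$. This set has codimension three, and it meets $s=t=0$ only in the closed orbit. Its other orbits are therefore closed orbits of $P_i$ or $P_{i+1}$ over $z$, each on a single boundary component. Localizing the equation at them shows that $P_i$ is of type A over $z$. Where $\phi$ is an isomorphism, $P_i=P_{i+1}$.
\end{proof}

\subsection{Conic presentations.}
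The coordinates $x,y$ obtained from two consecutive steps of the program need not be related. We therefore resolve $P_i$ by a rule which does not refer to coordinates, and show that this rule can be followed in any of them.

\begin{definition}
Let $M$ be a normal excellent scheme with a reduced boundary $D_M$, regular outside $D_M$. A \emph{conic presentation} of $M$ consists of an snc pair $(W,D_W)$ of dimension at most three, a non-zero section $f$ of a product of line bundles $L_1\otimes L_2$ on $W$, and an identification of an open subset $M^\circ\subset M$ with a neighbourhood of $\Sigma:=\{x=y=0\}$ in
\[
\{xy=f\}\subset L_1\oplus L_2.
\]
We require that $\Sigma$ is closed in $M$, that $D_M\cap M^\circ$ is the preimage of $D_W$, and that $M$ is snc outside $\Sigma$. We identify $\Sigma$ with $N:=\{f=0\}\subset W$. The presentation is \emph{reduced} if $N$ and $D_W$ have no common component.
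\end{definition}

The morphism $M^\circ\smallsetminus\Sigma\to W$ is smooth. In a reduced presentation, $M$ is snc at a point of $\Sigma$ if and only if $N$ is admissible there.

\begin{lemma}\label{operations}
Let $M$ have a conic presentation, and let $C\subset D_W$ be admissible of codimension at least two.
\begin{itemize}
\item[(a)] Suppose $f=tf'$, where $t$ defines a component of $D_W$. The blow-up of $M$ along the closure of $\{x=t=0\}$, or of $\{y=t=0\}$, has the presentation $(W,f')$. Only boundary components of this form can fail to be Cartier.
\item[(b)] Some blow-up of $M$, centred in the closure of the preimage of $C$, has a presentation given by $\Bl_CW$ and the pull-back of $f$.
\item[(c)] Suppose that $f\in I_C^2$, or that locally along $C$ we have $f\equiv at\bmod I_C^2$, with $a$ a unit and $t$ the equation of a component of $D_W$ containing $C$. Then the blow-up of $M$ along $C\subset\Sigma$ has a presentation over $\Bl_CW$ in the first case, and over one further admissible blow-up in the second. Up to boundary factors, the new $f$ is the strict transform of the old one. On the new $M^\circ$, the ideals $(x,y,I_C)$ and $I_C$ coincide.
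\end{itemize}
\end{lemma}

\begin{proof}
(a) One chart is $(x/t)\,y=f'$. On the other, $t=x\lambda$ and $y=\lambda f'$. This chart is regular, and its boundary is snc. The last assertion follows from the equation.

(b) The preimage of $C$ in $M^\circ\smallsetminus\Sigma$ is admissible and has dimension at most two. By Proposition \ref{ER}, its closure in $M\smallsetminus\Sigma$ becomes admissible after blow-ups centred outside $M^\circ$. We then blow up the ideal which equals $I_C\cO$ on $M^\circ$ and defines this closure elsewhere. Blow-ups commute with the flat morphism $M^\circ\to W$.

(c) Suppose $f\in I_C^2$. Where $I_C$ generates the exceptional ideal $(e)$, the equation is $(x/e)(y/e)=f/e^2$. At a remaining point, say $x$ generates this ideal and $I_C/x$ vanishes. There $y/x=f/x^2$ can be eliminated, so the blow-up is regular and its boundary is snc.

In the second case, write $I_C=(f,w)$, where the tuple $w$ includes the other boundary equations vanishing on $C$. Then $t=bf+q$, with $b$ a unit and $q\in(w)^2$. The scheme $M$ is regular along $C$, and the centre is $(x,y,w)$.

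Where $(w)$ generates the exceptional ideal $(e)$, the equation is $(x/e)(y/e)=f/e^2$. Here $f/e^2$ is a coordinate on the blow-up of $\Bl_CW$ along the stratum $e=t/e=0$, and these charts cover the strict transform of $N$. At a remaining point, say $x$ generates the ideal and $w/x$ vanishes. There $t=x^2(b\,y/x+q/x^2)$ with $q/x^2\in(w/x)^2$, so the boundary is snc.
\end{proof}

\begin{lemma}\label{rule}
Each orbit at which $P_i$ is not snc can be resolved, to an snc pair, by a finite sequence of blow-ups over it of the following types:
\begin{itemize}
\item[(1)] along a boundary component which is not Cartier;
\item[(2)] along the intersection of two boundary components containing a non-snc orbit;
\item[(3)] along a non-snc orbit lying on only one boundary component.
\end{itemize}
Types {\rm(2)} and {\rm(3)} are used only when all boundary components are Cartier.
\end{lemma}

\begin{proof}
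Blow-ups over the orbit depend only on the graded completion. So we may use the conic presentation over the two-dimensional local ring of $\kappa[\tau^{\pm1}]\langle u,t\rangle$ at $(u,t)$.

Type (1) is operation (a) of Lemma \ref{operations}, and it removes a boundary factor of $f$. When all boundary components are Cartier, operation (a) makes the presentation reduced without changing $M$. Type (2) is then the base change of the blow-up of a stratum of $D_W$. Its centre lies over the given orbit, because one of the two components is exceptional. In type (3), the restriction of $f$ to the boundary has order at least two, so operation (c) applies.

Each step of type (2) or (3) blows up a point of $W$ at which the curve $N$ is not admissible. The process therefore terminates, by embedded resolution of curves.
\end{proof}

We fix such a sequence for each orbit, using the same one for orbits common to several $P_i$. This gives snc schemes $\tilde P_i\to P_i$.

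\begin{proposition}\label{wall}
There is a projective equivariant morphism $\tilde B\to B$, centred over finitely many closed points of $Z\smallsetminus V$, such that $\tilde B$ is snc and restricts to $\tilde P_i$ over $P_i$ and to $\tilde P_{i+1}$ over $P_{i+1}$.
\end{proposition}

\begin{proof}
We may treat one closed point $z$ at a time, and only the second case of Proposition \ref{equation} requires an argument. Put $A:=\kappa[\tau^{\pm1}]\langle u,s,t\rangle$. The rings $R$ and $A[x,y]/(xy-f)$ have the same graded completion, hence the same equivariant blow-ups centred over $z$.

We work with $M=\{xy=f\}$ over the three-dimensional local scheme $W=\Spec A_{(u,s,t)}$. The divisible group $T(k)$ acts on it, and all our centres will be stable. Stable ideals are extended from homogeneous ones. Moreover, the snc property can be tested over $W$, since $W$ contains every homogeneous prime of $A$. We call a point \emph{central} if it lies over the origin of $M$, or of $W$.

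\emph{Step 1: central modifications.}
Since $s$ and $t$ have degrees of opposite signs on $\ell$, the linear part of $f$ involves at most one of them. So operation (c) applies to the origin. From then on, a point of $M^\circ$ is central if and only if its image in $W$ is. By operations (b) and (a), any central admissible blow-up of $W$, followed by the removal of the central boundary factors of $f$, is realized by a central modification of $M$.

\emph{Step 2: extension of the fixed sequences.}
The fibres of $P_i$ and $P_{i+1}$ over $z$ are disjoint, and the closure of each adds only the closed orbit. We extend the blow-ups of Lemma \ref{rule} one at a time. Type (1) extends by operation (a). Before a step of type (2) or (3), we make the presentation reduced, which is a central modification. Type (2) then extends to the blow-up of the intersection of the closures of the two components. On $M^\circ$ this is a base change from $W$, and outside $\Sigma$ it is admissible.

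For type (3), let $C\subset N$ be the closure of the centre, a curve contained in one boundary component $t=0$. By central point blow-ups we make $C$ admissible. If $f\in I_C^2$ generically, then this holds everywhere and operation (c) applies.

Otherwise, at a central point of $C$ choose parameters $(u,t,v)$ with $I_C=(u,t)$. We can write $f=av^jt+q$, with $a$ a unit and $q\in(u,t)^2$. If $j>0$, we blow up this point. At the new central point of $C$, the function $f$ becomes divisible by $v^2$, and dividing by $v^2$ replaces $j$ by $j-1$. So we reach $j=0$, and operation (c) applies.

\emph{Step 3: the central fibre.}
Now $M$ is snc at all non-central points. In a reduced presentation, $N$ is therefore admissible at all non-central points. Proposition \ref{ER} and Step 1 make it admissible everywhere, and then $M$ is snc.
\end{proof}

\subsection{Proof of Theorem \ref{wf}.}
Put $\tilde Y_i:=\tilde P_i/T$. Then $\tilde Y_0=Y_0$ and $\tilde Y_m=Y_m$. Apply Lemma \ref{git} to the scheme $\tilde B$ of Proposition \ref{wall}. For a large multiple of a character of positive (resp.\ negative) degree on $\ell$, the semistable locus is $\tilde P_i$ (resp.\ $\tilde P_{i+1}$). Hence $\tilde Y_i^{\can}\sim\tilde Y_{i+1}^{\can}$. By Lemmas \ref{last} and \ref{toric}, $Y_m^{\can}\sim Y$. Since $Y_0^{\can}=Y_0$, we obtain $Y_0\sim Y$. \qed

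\section{Extension of log resolutions in dimension four}\label{sec:ext}

In this section $X$ is a normal variety of dimension four with a reduced divisor $\Delta$, and $O\subset X$ is a dense open subset. A subset of a scheme over $X$ is \emph{vertical} if it lies over $X\smallsetminus O$. A log resolution over $O$ \emph{extends} if it is the restriction of a log resolution of $(X,\Delta)$.

\subsection{Contractions and dilations.}

\begin{lemma}\label{contract}
Let $M$ be a smooth fourfold with an snc boundary. Let $G$ be a boundary component which is a $\PP^r$-bundle over a smooth variety $P$, with $r\geq1$ and $\cO(G)$ of degree $-1$ on the lines of the fibres. Then $M$ is the blow-up along $P$ of a smooth separated algebraic space $M'$.
\begin{itemize}
\item[(i)] Suppose that along each fibre there are regular functions $x_0,\dots,x_r$ generating $\cO(-G)$, and regular functions $w$ restricting to local parameters of $P$, all defined on a Zariski neighbourhood of the fibre. Then $M'$ is a variety.
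\item[(ii)] Suppose that near each fibre every other boundary component meeting it cuts on $G$ a hyperplane bundle or the preimage of a smooth divisor of $P$, and that the hyperplanes are linearly independent. Then the image of the boundary is snc.
\end{itemize}
\end{lemma}

\begin{proof}
The first assertion is the classical contraction criterion. The contraction exists by \cite[Corollary 6.11]{Art70}, and it is smooth by the theorem on formal functions. In (i), the functions $(x,w)$ descend to a Zariski open subspace of $M'$ and define an \'etale morphism to $\A^4$ near the given point. A separated algebraic space which is \'etale over a scheme is a scheme \cite{Knu71}. In (ii), components of the first kind map to smooth divisors containing $P$, with independent conormal directions. Those of the second kind map to smooth divisors cutting an snc divisor on $P$.
\end{proof}

Let $M$ be a log resolution of $(X,\Delta)$ and $S$ a non-vertical boundary component. The other components cut an snc divisor $D_S$ on $S$. A vertical admissible centre in $S$ is admissible in $M$. Blowing it up in $M$ does not change $M$ over $O$, and it induces the corresponding blow-up of $S$. By Proposition \ref{ER}, we can in this way make the vertical locus of $S$ a union of components of $D_S$. We assume from now on that this has been done.

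For a vertical component $H$ of $D_S$, the blow-up of $M$ along $H$ is called a \emph{dilation}, as in N\'eron's smoothening process. It leaves $(S,D_S)$ unchanged and twists $\cO(S)|_S$ by $-H$. After dilating each $H$ once, there is a vertical boundary component $D_H$ of $M$ with trace exactly $H$. Near $S$, further dilations pull $D_H$ back to the new $D_H$. We extend the notation $D_H$ linearly to all vertical divisors on $S$.

\begin{lemma}\label{dilate}
Let $\Phi\subset S$ be a closed vertical subset, and let $\sigma$ be a rational section of a line bundle on $M$. Suppose that $\sigma$ is regular at every non-vertical point of $S$ which specializes into $\Phi$, and that $\sigma|_S$ is regular along $\Phi$. Then the pull-back of $\sigma$ is regular along $\Phi$ after sufficiently many dilations.
\end{lemma}

\begin{proof}
At a point of $\Phi$, let $e$ be an equation of $S$, and let $h$ be the product of the equations of the $D_H$ through the point. The ideal of denominators of $\sigma$ contains an element $h^n+ec$. If $\tilde\sigma$ is a regular lift of $\sigma|_S$, then $(h^n+ec)\sigma=h^n\tilde\sigma+ec'$ with $c'$ regular. After dilating each component $n+1$ times, we have $e=h^{n+1}e'$ with $e'$ an equation of $S$. Then
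\[
\sigma=\frac{\tilde\sigma+he'c'}{1+he'c}
\]
is regular at the given point. We conclude by quasi-compactness of $\Phi$.
\end{proof}

\subsection{Invariance under a blow-up.}

\begin{proposition}\label{updown}
Let $Y$ be a log resolution over $O$, and let $Y'$ be its blow-up along an irreducible admissible centre $C$ of codimension at least two. Then $Y$ extends if and only if $Y'$ extends.
\end{proposition}

\begin{proof}
If $Y$ extends, we make the closure of $C$ admissible by Proposition \ref{ER} and blow it up. Conversely, let $M$ be an extension of $Y'$. Let $E\subset Y'$ be the exceptional divisor and $S\subset M$ its closure.

\emph{Step 1: a projective bundle extending $E$.}
Choose a compactification $\bar Y$ of $Y$ over $X$. After vertical blow-ups, its vertical locus is the support of a Cartier divisor. By resolution in dimension at most two, we may also assume that the closure $\bar C$ of $C$ is smooth, and that its vertical locus and the closure of the induced boundary of $C$ form an snc divisor.

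The conormal bundle $\cN$ of $C$ has a subbundle $\bigoplus L_j$, with one line bundle for each boundary component containing $C$. Since $\dim\bar C\leq2$, the $L_j$ and the quotient bundle extend to vector bundles on $\bar C$. After twisting the extensions $\bar L_j$ by a large vertical divisor, the extension class extends too. We obtain a vector bundle $\bar\cN$ with a subbundle $\bigoplus\bar L_j$.

Let $S^\flat:=\PP(\bar\cN)$ be the bundle of rank one quotients. Its boundary consists of the hyperplane bundles defined by the $\bar L_j$ and the preimage of the boundary of $\bar C$. It agrees with $(S,D_S)$ over $O$. By Theorem \ref{wf}, there is a chain
\[
S=S_0,\ S_1,\ \dots,\ S_n=S^\flat
\]
of admissible blow-ups and blow-downs along irreducible vertical centres. Each $S_i$ dominates $S_0$ or $S^\flat$, so its vertical locus is a union of boundary components. We will change $M$ vertically so that the closure of $E$ runs through this chain.

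\emph{Step 2: lifting functions.}
For a vertical closed point $z\in S_i$, let $E_z$ be the affine scheme of points of $E$ specializing to $z$. We claim that every function on $E_z$ lifts to a rational function on $Y'$ regular at all points of $E_z$, and that one such rational function generates the ideal of $E$ at all these points.

For $S_0$, we use the local ring of $M$ at $z$, with a lift of the vertical equation inverted. For $S^\flat$, let $\mathcal A$ be the local ring of $\bar Y$ at the image of $z$, with the vertical equation inverted. Local functions on $\bar C$ lift to $\mathcal A$, and a local basis of $\bar\cN$ lifts to elements $f_0,f_1,\dots$ of $I_C\mathcal A$. One of them, say $f_0$, generates the ideal of $E$ along $E_z$. The ring $\cO(E_z)$ is a localization of the image of $\mathcal A[f_j/f_0]$.

The claim passes to localizations, because a lift of a unit is invertible at all points of $E_z$. If $z\in S_i$ maps to $z'$ in $S_0$ or $S^\flat$, then $\cO(E_z)$ is a localization of the factorial ring $\cO(E_{z'})$. This proves the claim.

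\emph{Step 3: preparing a blow-down of $S$.}
Blow-ups in the chain are induced by blow-ups of $M$. So suppose that $S=S_i$ and that $\varphi:S\to S':=S_{i+1}$ is the blow-up of a centre $Z$. Its exceptional divisor $F$ is a $\PP^r$-bundle over $Z$. After dilating, put $G:=D_F$. Let $z\in Z$ be a closed point, $\Phi$ its fibre, and $\ell\subset\Phi$ a line.

We apply Lemma \ref{dilate} to the lifts provided by Step 2, viewed as sections of suitable line bundles. After enough dilations, the following hold on a Zariski neighbourhood of $\Phi$ in $M$.
\begin{itemize}
\item Equations of $Z$ in $S'$ lift to functions $x_0,\dots,x_r$ generating $\cO(-G)$, and local parameters of $Z$ lift to regular functions $w$.
\item For every vertical divisor $H'$ on $S'$, the divisor $D_{\varphi^*H'}$ is principal. Indeed, a lift of a local equation of $H'$ generates $\cO(-D_{\varphi^*H'})$.
\item The divisor $S$ is linearly equivalent to $D_H$ for some vertical divisor $H$ on $S$. Indeed, the generator of the ideal of $E$ restricts to a section of $\cO(-S)|_S$ whose divisor near $\Phi$ is vertical, say $-H$. It then generates $\cO(-S+D_H)$.
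\end{itemize}
These properties are open in $z$ and persist under further dilations. So we may assume that they hold for all $z\in Z$.

The centre $Z$ lies in a vertical boundary component of $S'$, whose strict transform has degree $1$ on $\ell$. Dilating along that strict transform lowers $S\cdot\ell$ by one, and dilating along $F$ raises it by one. We can therefore arrange that
\[
S\cdot\ell=G\cdot\ell=-1.
\]
A vertical divisor on $S$ of degree zero on $\ell$ is pulled back from $S'$. Hence, near each fibre $\Phi$, there is a rational function $\lambda$ with divisor $S-G$.

\emph{Step 4: the flip.}
The normal bundle of $F=S\cap G$ restricts to $\cO(-1)^{\oplus2}$ on the fibres. Let $\tilde M$ be the blow-up of $M$ along $F$. Its exceptional divisor is $\tilde G=F\times_ZP$, for a $\PP^1$-bundle $P$ over $Z$. The strict transforms of $S$ and $G$ cut on $\tilde G$ the preimages of two disjoint sections of $P$, given locally by $\lambda=0$ and $\lambda=\infty$.

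By Lemma \ref{contract}, we can contract $\tilde G$ to $P$ and obtain a smooth algebraic space $M'$. Condition (i) holds with the functions $(x_j;\lambda,w)$ where $\lambda\neq\infty$, and with $(\lambda x_j;\lambda^{-1},w)$ where $\lambda\neq0$. So $M'$ is a variety.

Condition (ii) follows from the admissibility of $Z$, provided no boundary component of $M$ cuts on $S$ two components that both meet $\Phi$. Two such components would be disjoint. This forces $r=1$, with $Z$ contained in the images of both. Neither is vertical, since each vertical component has its own divisor $D_H$. The curve $Z$ would then lie on three boundary components of $S'$, which is impossible.

The contracted fibres map to points of $X$, so $M'$ is proper over $X$. It is an extension of $Y'$ in which the closure of $E$ is $S'$, with its given boundary.

\emph{Step 5: the contraction.}
Repeating Steps 3 and 4, we reach $S=S^\flat$. The bundle $\cO(S)$ has degree $-1$ on the lines in the fibres of $S\to\bar C$, because this holds over $O$. By Lemma \ref{contract}, we can contract $S$ to $\bar C$. The result is proper over $X$ and equals $Y$ over $O$. Condition (ii) holds by the construction of $S^\flat$.

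It remains to ensure condition (i) along a vertical fibre $\Phi$. As in Step 3, after enough dilations, local parameters of $\bar C$ lift to regular functions near $\Phi$. Every vertical divisor $H$ on $S$ is pulled back from $\bar C$, so $D_H$ is principal near $\Phi$. The functions $f_j$ of Step 2 restrict to generators of the tautological bundle, which differs from $\cO(-S)|_S$ by a vertical divisor. By Lemma \ref{dilate}, they generate $\cO(-S-D_H)$ near $\Phi$ for some vertical $H$. Dividing them by an equation of $D_H$ gives generators of $\cO(-S)$. Hence the contraction is a variety, and it extends $Y$.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}
We first prove the extension statement announced in the introduction.

\begin{theorem}\label{extension}
If $(X,\Delta)$ has a log resolution, then every log resolution over a dense open subset $O\subset X$ extends.
\end{theorem}

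\begin{proof}
Let $Y$ be a log resolution over $O$ and $M$ one over $X$. The set of points of $O$ over which they differ is closed. Since $X$ is normal, it has codimension $c\geq2$. Suppose that $c\leq3$, and let $\xi$ be one of its finitely many generic points of codimension $c$.

Over $\cO_{X,\xi}$, the two resolutions are connected by admissible blow-ups and blow-downs centred in the closed fibre. For $c=2$, this is the factorization of birational maps of regular surfaces. For $c=3$, we first make both closed fibres divisors, using Proposition \ref{ER}, and then apply Theorem \ref{wf}.

Each of these chains spreads out to a neighbourhood of $\xi$, and it is trivial away from the closure of $\xi$. Remove from $O$ the other components of the set where $Y$ and $M$ differ, and a suitable proper closed subset of each of these closures. We obtain an open subset $O'$, whose complement in $O$ has codimension greater than $c$, over which $M$ and $Y$ are connected by admissible blow-ups and blow-downs. By Proposition \ref{updown}, applied to $O'\subset X$, the restriction of $Y$ to $O'$ extends. We replace $M$ by this extension.

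After at most two such replacements, $M$ and $Y$ differ only over a finite set of closed points of $O$. We remove the fibres of $M$ over these points and glue in $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X_0$ be the snc locus of $(X,\Delta)$. Cover $X$ by open subsets $X_1,\dots,X_n$ having log resolutions. We start with the identity of $X_0$, and suppose that it has been extended to a log resolution over $X_0\cup\dots\cup X_{j-1}$. By Theorem \ref{extension}, its restriction to the intersection with $X_j$ extends to $X_j$. Gluing gives a log resolution over $X_0\cup\dots\cup X_j$. For $j=n$ we obtain a strong log resolution.
\end{proof}

\section{Patching of uniformizations and locally graded singularities}\label{sec:app}

\subsection{Proof of Corollary \ref{patching}.}
By (LU) and the quasi-compactness of the Zariski--Riemann space, there are finitely many smooth affine models $V_j$ such that every valuation has a centre on one of them. Let $\bar V_j$ be projective closures. Given $(X,\Delta)$, let $X'$ be the normalization of the closure of the graph of $X\dashrightarrow\prod\bar V_j$. Let $\Delta'$ be the sum of the strict transform of $\Delta$ and the exceptional divisors.

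Every point of $X'$ is the centre of a valuation, so it maps into some $V_j$. An affine neighbourhood of it is then an open subset of the blow-up of $V_j$ along an ideal. We multiply this ideal by a non-zero ideal vanishing on the image of $\Delta'$ and apply (LP). This gives a log resolution of $(X',\Delta')$ near the given point.

By Theorem \ref{main}, $(X',\Delta')$ has a log resolution, which is also a log resolution of $(X,\Delta)$. A second application of Theorem \ref{main} gives a strong one. \qed

\subsection{Proof of Corollary \ref{graded}.}
Normalization preserves the smooth locus, commutes with \'etale morphisms and lifts torus actions. Log resolutions pull back along \'etale morphisms. By Theorem \ref{main} and Sumihiro's theorem, it therefore suffices to find a log resolution of a normal affine fourfold $X$ with an effective $\Gm$-action.

Such a variety is described by a proper polyhedral divisor on a normal threefold $Y$ (see \cite{AH06} and, in our setting, \cite[Section 2.3]{MN26}). Choose a smooth dense open subset $Y^\circ\subset Y$, disjoint from the support of this divisor, such that $U:=Y^\circ\times\Gm$ is an open subset of $X$. By \cite[Propositions 3.9 and 3.11]{MN26}, applied with the closed set $Y\smallsetminus Y^\circ$, there is a proper birational morphism $\tilde X\to X$ such that $U\subset\tilde X$ is a toroidal embedding without self-intersection. A toroidal resolution \cite{KKMS73} makes the complement of $U$ an snc divisor. This divisor contains all the exceptional divisors over $X$. \qed

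\begin{example}
Let $X\subset\A^5$ be an irreducible hypersurface whose equation has at most five monomials. The differences of the exponents span a lattice of rank at most four, so a one-parameter subgroup of the diagonal torus preserves $X$. It acts non-trivially unless $X$ is a coordinate hyperplane. Hence every fourfold which is Zariski locally \'etale over such hypersurfaces has a resolution preserving its smooth locus. The hypersurface and the grading may vary from point to point.
\end{example}

\begin{remark}
Dimension four enters twice. The centres in Proposition \ref{updown} have dimension at most two, so Proposition \ref{ER} applies to them. The exceptional divisors, and the local rings at non-closed points, have dimension at most three, so Theorem \ref{wf} applies to them. We do not know whether Theorem \ref{main} can be proved in higher dimension by this method, nor whether the flips can be arranged to preserve projectivity.
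\end{remark}

\end{document}
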